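\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sn{\mathbb{S}^n}
\def\de{\partial}
\def\e{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Infinitely many minimizing $n$-harmonic spheres]
{On the existence of infinitely many minimizing $n$-harmonic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq3$ and let $h$ be a smooth metric on $\Sn$. We prove that the conformal energy of maps from the round sphere to $(\Sn,h)$ has minimizers in infinitely many degrees if and only if $h$ is not conformally round. For a generic metric on any closed simply connected target $N$, infinitely many homotopy classes contain a minimizer as soon as $\pi_n(N)$ is infinite.
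\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $n\geq 3$, let $\Sn$ be the round unit sphere, and let $(N,h)$ be a smooth, closed and connected Riemannian manifold, isometrically embedded in some $\R^\ell$. Given $\alpha\in\pi_n(N)$, we study the minimization problem
\begin{equation}\tag{$\mathrm{P}_\alpha$}\label{eq:P}
e(\alpha):=\inf\big\{E(u):\ u\in C^1(\Sn;N)\text{ freely homotopic to }\alpha\big\},
\end{equation}
where
$$E(u):=\int_{\Sn}|du|^n$$
and $|du|$ is the Hilbert--Schmidt norm. We say that $\alpha$ is \emph{attained} if \eqref{eq:P} has a minimizer, and we always count classes up to free homotopy. Minimizers are \emph{$n$-harmonic maps}, that is, weak solutions of
\begin{equation}\label{eq:EL}
\mathrm{div}\big(|du|^{n-2}du\big)=|du|^{n-2}\,\mathrm{II}(u)(du,du),
\end{equation}
where $\mathrm{II}$ is the second fundamental form of $N$.

\medskip

The energy $E$ is conformally invariant, so \eqref{eq:P} is a critical problem: a minimizing sequence may break into several spheres. Its model is the case $n=2$, treated by Sacks and Uhlenbeck \cite{SU}, where some classes may already fail to be attained \cite{Fut}. For $n\geq3$ the failure can be drastic. If $N$ is the round $\Sn$, Liouville's theorem implies that only the degrees $0$ and $\pm1$ are attained. This leads to the following problem:
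\begin{center}
{\it Find the targets for which infinitely many classes are attained.}
\end{center}
The general existence theorem is due to \cite{SU} for $n=2$, and to Duzaar and Kuwert \cite{DK} and Kawai, Nakauchi and Takeuchi \cite{KNT} in higher dimension.

\begin{theorem}\label{thm:known}
The attained elements of $\pi_n(N)$ generate $\pi_n(N)$.
\end{theorem}

We refer to \cite{DML,MS} for other approaches and for fractional energies, and to \cite{MMS} for min-max solutions. If $\pi_n(N)=\Z$, Theorem \ref{thm:known} is compatible with $\pm1$ being the only nontrivial attained classes.

The closest earlier result is due to Rivi\`ere \cite{Riv}, who proved that infinitely many classes of $\pi_3(\mathbb{S}^2)$ are attained. Further results of this type, and minimizers of Hopf degree $|d|\leq6$, have been obtained by Detaille, Grzela and Mazowiecka \cite{DGM}. Rivi\`ere's argument rests on the \emph{sublinear} growth $e(d)\simeq|d|^{3/4}$. It cannot apply when the classes are detected by real homology, for instance when $N$ is diffeomorphic to $\Sn$, since $e$ then grows linearly. We are not aware of any metric on $\Sn$, $n\geq3$, for which infinitely many degrees were known to be attained.

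\medskip

Our use of bubbles is suggested by the search for a second solution of critical semilinear equations. Biagi and Vecchi \cite{BV}, building on \cite{ABC,BN,Tar}, argue as follows for a mixed local-nonlocal operator:
\begin{itemize}
\item[i)] they start from a solution which locally minimizes the energy;
\item[ii)] they attach to it a concentrated bubble, whose interaction with the solution lowers the energy;
\item[iii)] they use an additional parameter to make the competing error smaller than this gain, see \cite[Lemma 5.2]{BV};
\item[iv)] they obtain a new solution from the resulting strict inequality.
\end{itemize}
For harmonic maps from a disc, step ii) goes back to Brezis and Coron \cite{BC} and Jost \cite{Jost}.

In our setting there is no explicit bubble, and the functional contains no parameter. We take as bubbles concentrated copies of the given minimizer, and their \emph{number} plays a role similar to that of the parameter in iii). The gain is fixed in advance, while the gluing error becomes arbitrarily small if enough copies are used. Recall that $u$ is \emph{weakly conformal} if $u^*h$ is at every point a multiple, possibly zero, of the metric of the domain. Our first result is the following strict inequality.

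\begin{theorem}\label{thm:strict}
Assume that $u\in C^1(\Sn;N)$ is not weakly conformal. Then there is a Lipschitz map $f:\Sn\to\Sn$, of some degree $k\geq1$, such that
$$E(u\circ f)<k\,E(u).$$
\end{theorem}

To obtain new minimizers we need a topological assumption:
\begin{itemize}
\item[(H)] there is a function $\nu:\pi_n(N)\to[0,\infty)$, not identically zero and invariant under the action of $\pi_1(N)$, such that $\nu(\alpha+\beta)\leq\nu(\alpha)+\nu(\beta)$ and $\nu(k\alpha)=|k|\,\nu(\alpha)$ for all $\alpha,\beta$ and all $k\in\Z$.
\end{itemize}
If $\pi_1(N)$ is finite, (H) holds exactly when $\pi_n(N)$ is infinite. Indeed, $\pi_n(N)$ is then finitely generated, and one can average a norm on $\pi_n(N)\otimes\R$ over $\pi_1(N)$. For any fundamental group, (H) holds if some closed $n$-form $\omega$ has a nonzero integral over a sphere, with $\nu(\alpha)=|\int_\alpha\omega|$.

\begin{corollary}\label{cor:alt}
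Assume \emph{(H)}. Then either infinitely many classes are attained, or some nonconstant minimizer is weakly conformal.
\end{corollary}

For $n=2$ all harmonic spheres are weakly conformal. For $n\geq3$ conformality is an overdetermined condition, and this leads to our main result.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and assume \emph{(H)}. Suppose that one of the following holds:
\begin{itemize}
\item[a)] $\dim N<n$;
\item[b)] $\dim N=n$ and $h$ is not locally conformally flat;
\item[c)] $\dim N>n$ and $h\in\mathcal{G}$, where $\mathcal{G}$ is the open and dense set of smooth metrics given by Lemma \ref{lem:generic}.
\end{itemize}
Then there are $K>1$ and $L_0>0$ such that, for every $L\geq L_0$, some attained class $\alpha$ satisfies
$$L<e(\alpha)\leq KL.$$
In particular, infinitely many classes are attained, and the number of those with energy at most $L$ grows at least like $\log L$.
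\end{theorem}

Thus, for a generic metric on a manifold with finite fundamental group, the obvious necessary condition that $\pi_n(N)$ be infinite is also sufficient. Some restriction on the metric is needed in c): on the round product $\Sn\times\mathbb{S}^{n+1}$, minimizers have constant second component, so only three classes are attained.

Finally, when the target is a sphere we can answer the above problem for every metric.

\begin{theorem}\label{thm:sphere}
Let $n\geq3$ and let $N=(\Sn,h)$, where $h$ is any smooth metric.
\begin{itemize}
\item[a)] If $N$ is conformally diffeomorphic to the round sphere, the attained degrees are $0$ and $\pm1$.
\item[b)] Otherwise, there is $K'>1$ such that the interval $(d,K'd]$ contains an attained degree for every integer $d\geq1$.
\end{itemize}
\end{theorem}

Assertion a) is classical and is included for comparison. Our method does not identify the attained degrees in b), and we do not claim that all degrees are attained.

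\medskip

\noindent\emph{Plan of the paper:}
\begin{itemize}
\item Section \ref{sec:prel} contains the facts on homotopy classes, regularity and splitting of minimizing sequences that we need.
\item In Section \ref{sec:strict} we construct the maps $f$, and we prove Theorem \ref{thm:strict} and Corollary \ref{cor:alt}.
\item Section \ref{sec:main} is devoted to Theorem \ref{thm:main}.
\item In Section \ref{sec:sphere} we deduce Theorem \ref{thm:sphere}.
\end{itemize}

\section{Preliminaries}\label{sec:prel}
The material of this section is essentially known. We give proofs in order to have the statements in the precise form required later.

\medskip

\noindent\textbf{Notation.} We write $E(u;A)=\int_A|du|^n$. We often identify $\Sn$ with $\R^n\cup\{\infty\}$ by stereographic projection. The form $|du|^n\,d\mathrm{vol}$ is conformally invariant, so in these coordinates it can be computed with the Euclidean metric. The operator norm of a matrix is denoted by $\|\cdot\|$. Two elements of $\pi_n(N)$ are freely homotopic exactly when they lie in the same $\pi_1(N)$-orbit, so $e$ and $\nu$ are also functions of the free class.

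\medskip

\noindent\textbf{i) Homotopy classes of Sobolev maps.} The following lemma goes back to \cite{ScU}; see also \cite{BNvmo}.

\begin{lemma}\label{lem:class}
Every $u\in W^{1,n}(\Sn;N)$ has a free homotopy class $[u]$, which is the usual one if $u$ is continuous. There is $\eta=\eta(n,N)>0$ such that:
\begin{itemize}
\item[a)] for every $\rho\in(0,\pi]$ there is $c_\rho>0$ such that $[u]=[v]$ whenever $u$ and $v$ have energy at most $\eta$ on each geodesic ball of radius $\rho$ and $\|u-v\|_{L^1}\leq c_\rho$;
\item[b)] $E(u)\geq e([u])$;
\item[c)] $e(\alpha)\geq\eta$ for every $\alpha\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\delta_0>0$ such that the nearest point projection $\Pi$ onto $N$ is smooth on the $3\delta_0$-neighbourhood of $N$. For $0<r\leq\pi$, let $u_r(x)$ be the mean of $u$ over the geodesic ball $B_r(x)$. Poincar\'e's inequality gives
$$\dist(u_r(x),N)^n\leq C\,E(u;B_r(x)),$$
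and we set $\eta=\delta_0^n/C$. Suppose that $u$ has energy at most $\eta$ on all balls of radius $\rho$, as is the case for small $\rho$. Then the maps $\Pi\circ u_r$, $0<r\leq\rho$, are continuous and mutually homotopic, and we define $[u]$ to be their class. For continuous $u$ they converge uniformly to $u$ as $r\to0$.

For a), take $c_\rho=\delta_0|B_\rho|$. Then $|u_\rho-v_\rho|\leq\delta_0$, and the linear homotopy between $u_\rho$ and $v_\rho$ can be projected onto $N$. Assertion b) follows from a) and the strong density of smooth maps in $W^{1,n}(\Sn;N)$, proved in \cite{ScU}. Finally, if $E(u)\leq\eta$ we can take $\rho=\pi$. Since $u_\pi$ is constant, this gives c).
\end{proof}

\noindent\textbf{ii) Regularity.} We use the following results.
\begin{itemize}
\item[(R1)] If $B\subset\R^n$ is a ball and $u\in W^{1,n}(B;N)$ minimizes $E(\cdot;B)$ among the maps with the same trace, then $u$ is locally $C^{1,\tau}$ for some $\tau>0$ and solves \eqref{eq:EL}; see \cite{HL}.
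\item[(R2)] If $v:\R^n\to\R^\ell$ weakly solves $\mathrm{div}(|dv|^{n-2}dv)=F$ with $|dv|,|F|\leq C$, then $dv$ is H\"older continuous on unit balls, with exponent and constant depending only on $n$, $\ell$ and $C$; see \cite{Tol}.
\item[(R3)] A $C^1$ solution of \eqref{eq:EL} is smooth on $\{du\neq0\}$. On this set the system is locally uniformly elliptic, so the classical Schauder theory applies.
\end{itemize}

\begin{lemma}\label{lem:reg}
If $u\in W^{1,n}(\Sn;N)$ and $E(u)=e([u])$, then $u$ is a $C^1$ solution of \eqref{eq:EL}. In particular, $[u]$ is attained.
\end{lemma}

\begin{proof}
Choose $\rho$ such that $u$ has energy at most $\eta/2$ on all balls of radius $\rho$. Let $B$ be a ball of radius at most $\rho$ with $|B|\,\mathrm{diam}(N)\leq c_\rho$. If $v=u$ outside $B$ and $E(v;B)<E(u;B)$, then $[v]=[u]$ by Lemma \ref{lem:class}\,-\,a), which contradicts Lemma \ref{lem:class}\,-\,b). Hence (R1) applies in $B$.
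\end{proof}

\noindent\textbf{iii) Irreducible classes.} The next two statements are versions of the decomposition theorems in \cite{SU,DK,VS}.

\begin{definition}
Let $\e>0$. An element $\alpha\neq0$ of $\pi_n(N)$ is \emph{$\e$-irreducible} if
$$e(\beta)+e(\gamma)\geq e(\alpha)+\e\quad\text{whenever $\alpha=\beta+\gamma$ with $\beta,\gamma\neq0$}.$$
\end{definition}

\begin{lemma}\label{lem:compact}
Let $L,\e>0$. The $\e$-irreducible elements with $e(\alpha)\leq L$ are attained, and they belong to finitely many free classes.
\end{lemma}

\begin{proof}
Let $\{\alpha_j\}_j$ be any sequence of such elements. It suffices to show that a subsequence lies in a single free class, and that this class is attained.

Choose $u_j\in C^1(\Sn;N)$ in the class of $\alpha_j$ with $E(u_j)\leq e(\alpha_j)+1/j$, and set $\mu_j=|du_j|^n\,d\mathrm{vol}$. By Hersch's lemma \cite{Her}, every nonzero finite measure without atoms on $\Sn\subset\R^{n+1}$ is carried by some orientation-preserving M\"obius map to a measure with barycentre $0$. We may therefore assume that each $\mu_j$ has barycentre $0$.

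Along a subsequence, $u_j\to u$ weakly in $W^{1,n}$ and strongly in $L^1$, and $\mu_j\rightharpoonup\mu$. The mass of $\mu$ is $m=\lim_je(\alpha_j)\geq\eta$. Since $\mu$ has barycentre $0$,
\begin{equation}\label{eq:half}
\mu(\{x\})\leq m/2\quad\text{for every }x\in\Sn.
\end{equation}

\textsc{Step I).} We prove that $\mu$ has no atoms. Fix a point, and use stereographic coordinates in which it is the origin. Given a small $\theta>0$, choose $R$ with $\mu(\overline{B}_{2R}\setminus\{0\})<\theta$. For large $j$, using \eqref{eq:half}, we have
$$\mu_j(\overline{B}_{2R}\setminus B_R)<\theta,\qquad\mu_j(\overline{B}_{2R})<m/2+\theta.$$
Hence there is $r=r_j\in(R,2R)$ with $r\int_{\de B_r}|du_j|^n\leq2\theta$. By Morrey's inequality on the $(n-1)$-dimensional sphere $\de B_r$, the oscillation of $u_j$ there is at most $C\theta^{1/n}$. Pick $p\in u_j(\de B_r)$ and set
$$z(x)=\Pi\Big(p+\frac{|x|}{r}\Big(u_j\Big(\frac{rx}{|x|}\Big)-p\Big)\Big),\qquad x\in B_r.$$
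This map is Lipschitz, agrees with $u_j$ on $\de B_r$, and satisfies $E(z;B_r)\leq C\theta$ with $C=C(n,N)$. Define
$$u_j'(x)=\begin{cases}u_j(x)&|x|\leq r,\\ z(r^2x/|x|^2)&|x|>r,\end{cases}
\qquad
u_j''(x)=\begin{cases}z(x)&|x|\leq r,\\ u_j(x)&|x|>r.\end{cases}$$
With a base point on $\de B_r$, the class of $u_j$ is the sum of those of $u_j'$ and $u_j''$. Thus $\alpha_j=\beta_j+\gamma_j$, where
\begin{equation}\label{eq:split}
e(\beta_j)\leq\mu_j(B_r)+C\theta,\qquad e(\gamma_j)\leq E(u_j)-\mu_j(B_r)+C\theta.
\end{equation}
For $\theta$ small and $j$ large, $\e$-irreducibility forces $\beta_j=0$ or $\gamma_j=0$. The second option would give $e(\alpha_j)\leq m/2+(C+1)\theta$, which is false. So $\gamma_j=\alpha_j$, and \eqref{eq:split} yields $\mu_j(B_R)\leq1/j+C\theta$. It follows that $\mu(\{0\})\leq C\theta$, and $\theta$ is arbitrary.

\medskip

\textsc{Step II).} By Step I and compactness, there is $\rho>0$ such that every closed geodesic ball of radius $2\rho$ has $\mu$-measure less than $\eta$. Using a finite $\rho$-net, we see that for large $j$ the map $u_j$ has energy at most $\eta$ on every ball of radius $\rho$. By lower semicontinuity the same holds for $u$. Lemma \ref{lem:class}\,-\,a) now gives $[u_j]=[u]$ for large $j$. Consequently $E(u)\leq m=e([u])$, and we conclude by Lemma \ref{lem:class}\,-\,b) and Lemma \ref{lem:reg}.
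\end{proof}

Assuming (H), and with the convention $\sup\varnothing=0$, we set
$$\Lambda(L):=\sup\Big\{\frac{\nu(\alpha)}{e(\alpha)}:\ \alpha\neq0,\ e(\alpha)\leq L\Big\}.$$

\begin{proposition}\label{prop:ratio}
For every $L>0$ the supremum $\Lambda(L)$ is finite, and it does not change if it is restricted to attained classes.
\end{proposition}

\begin{proof}
Let $0<\e\leq\eta/2$, and let $\alpha\neq0$ satisfy $e(\alpha)\leq L$. If $\alpha$ is not $\e$-irreducible, then $\alpha=\beta+\gamma$ with $\beta,\gamma\neq0$ and $e(\beta)+e(\gamma)<e(\alpha)+\e$. By Lemma \ref{lem:class}\,-\,c), both $e(\beta)$ and $e(\gamma)$ are at most $e(\alpha)-\eta/2$. We repeat the procedure on the summands, and it stops after at most $2L/\eta$ generations. With $Q=2^{2L/\eta}$ we obtain
$$\alpha=\alpha_1+\dots+\alpha_q,\qquad q\leq Q,\qquad\sum_{i=1}^qe(\alpha_i)\leq e(\alpha)+Q\e,$$
where each $\alpha_i$ is $\e$-irreducible and $e(\alpha_i)\leq L$.

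Taking $\e=\eta/2$, Lemma \ref{lem:compact} shows that $\nu(\alpha)\leq\sum_i\nu(\alpha_i)$ is bounded in terms of $L$. Since $e(\alpha)\geq\eta$, we get $\Lambda(L)<\infty$. Next, let $\Lambda'(L)$ be the supremum restricted to attained classes. The $\alpha_i$ are attained, so
$$\nu(\alpha)\leq\Lambda'(L)\big(e(\alpha)+Q\e\big).$$
Letting $\e\to0$ gives $\Lambda(L)\leq\Lambda'(L)$, and the opposite inequality is trivial.
\end{proof}

\section{Piecewise M\"obius maps and the proof of Theorem \ref{thm:strict}}\label{sec:strict}
In this section we show that a linear map on a ball extends to a self-map of $\Sn$ which is conformal and orientation-preserving outside that ball, except on a set of small energy. We combine two known devices. The first is folding, as in the theory of piecewise isometries \cite{Gro,DM}. The second is inversion in the balls of a packing, used by Iwaniec and Martin \cite{IM} to construct irregular weakly quasiregular maps; see also Yan \cite{Yan} for affine boundary values.

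\begin{lemma}\label{lem:fold}
Let $\mathcal{O}\subset\R^n$ be bounded and open, let $v\in C^\infty(\R^n;\R^n)$, and let $M>0$ satisfy $\|Dv\|\leq M$ on $\mathcal{O}$. For every $\delta>0$ there are a locally Lipschitz map $w:\R^n\to\R^n$ and finitely many disjoint closed balls $D_i\subset\mathcal{O}$ such that:
\begin{itemize}
\item[i)] $w=v$ outside $\mathcal{O}$, while $|w-v|\leq1$ and $\|Dw\|\leq M+2$ a.e.\ in $\mathcal{O}$;
\item[ii)] on each $D_i$ the map $w$ is affine, with $M^{-1}Dw\in O(n)$;
\item[iii)] $|\mathcal{O}\setminus\bigcup_iD_i|\leq\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1/4)$. Take finitely many closed cubes in $\mathcal{O}$, with disjoint interiors and common side $s\leq1$, which cover $\mathcal{O}$ up to measure $\theta$. If $s$ is small enough, on each cube $Q$ with centre $x_Q$ we have
$$|v(x)-v(x_Q)-Dv(x_Q)(x-x_Q)|\leq\theta s.$$
Write $Dv(x_Q)=A_1\,\mathrm{diag}(a_1,\dots,a_n)A_2$, with $A_1,A_2\in O(n)$ and $0\leq a_i\leq M$. Choose continuous piecewise affine functions $z_i:\R\to\R$, with slopes $\pm M$ and locally finitely many corners, such that $|z_i(t)-a_it|\leq\theta s/n$. Set
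$$z(x)=v(x_Q)+A_1\big(z_1(y_1),\dots,z_n(y_n)\big),\qquad y=A_2(x-x_Q).$$
Then $|z-v|\leq2\theta s$ on $Q$. Away from finitely many hyperplanes, $z$ is locally affine in $Q$ with $M^{-1}Dz\in O(n)$. On $Q$ we define
$$w=v+\chi\,(z-v),\qquad\chi(x)=\min\Big\{1,\frac{\dist(x,\de Q)}{\theta s}\Big\},$$
and outside the cubes we put $w=v$. Assertion i) follows from the identity
$$Dw=(1-\chi)Dv+\chi Dz+(z-v)\otimes\nabla\chi.$$

On the concentric cube of side $(1-2\theta)s$ we have $w=z$. Hence $w$ is locally affine, with $M^{-1}Dw\in O(n)$, on an open set $\mathcal{O}'\subset\mathcal{O}$ such that $|\mathcal{O}\setminus\mathcal{O}'|\leq\theta+2n\theta|\mathcal{O}|$. By Vitali's theorem, finitely many disjoint closed balls in $\mathcal{O}'$ cover it up to measure $\theta$. For small $\theta$ these balls satisfy ii) and iii).
\end{proof}

\begin{proposition}\label{prop:f}
For every matrix $T\in\R^{n\times n}$ there is $C_T\geq\|T\|$ with the following property. For every $\delta>0$ there are a Lipschitz map $f:\Sn\to\Sn$ of positive degree and an open set $Z\subset B_2\setminus\overline{B}_1$ with $|Z|\leq\delta$ such that:
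\begin{itemize}
\item[i)] $f(x)=Tx$ on $B_1$, $f(x)=x$ outside $B_2$, and $f^{-1}(\infty)$ is finite;
\item[ii)] $|f|\leq C_T$ and $\|Df\|\leq C_T$ a.e.\ in $Z$;
\item[iii)] a.e.\ outside $B_1\cup Z$, the matrix $Df$ is a positive multiple of a rotation.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a smooth map $v:\R^n\to\R^n$ equal to $Tx$ on $B_1$ and to $x$ outside $B_2$. Apply Lemma \ref{lem:fold} with $\mathcal{O}=B_2\setminus\overline{B}_1$ and $M=\max\|Dv\|$, and set $Z=\mathcal{O}\setminus\bigcup_iD_i$.

On a ball $D_i=\overline{B}_\rho(a)$ we have $w(x)=b+A(x-a)$ with $M^{-1}A\in O(n)$. If $\det A<0$, we define
$$f(x)=b+\rho^2A\,\frac{x-a}{|x-a|^2}\quad\text{on }D_i,\qquad f(a)=\infty.$$
This M\"obius map preserves the orientation, being the composition of two that reverse it, and it agrees with $w$ on $\de D_i$. Everywhere else we put $f=w$, with $f(\infty)=\infty$.

Only finitely many balls are modified, so $f$ is Lipschitz for the round metric. Assertions i)\,--\,iii) hold with $C_T=M+2+\max_{\overline{B}_2}|v|$, which does not depend on $\delta$. Counting the preimages of $\infty$, we see that $\deg f$ equals one plus the number of modified balls.
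\end{proof}

We can now prove the key estimate. For $u\in C^1(\Sn;N)$, let $g_u=(du)^t\,du$ be the matrix of $u^*h$ in the Euclidean coordinates. We denote by $\mathcal{S}$ the set of symmetric positive semidefinite $n\times n$ matrices.

\begin{lemma}\label{lem:key}
Let $g\in\mathcal{S}$ not be a multiple of the identity. There are an integer $k\geq1$ and constants $R,\sigma,c>0$, depending only on $g$, with the following property. If $u\in C^1(\Sn;N)$ satisfies
\begin{equation}\label{eq:close}
|g_u-g|\leq\sigma\quad\text{on }\overline{B}_{Rr}(x_0)
\end{equation}
for some $x_0\in\R^n$ and $r>0$, then there is a Lipschitz map $f_r:\Sn\to\Sn$ of degree $k$ such that
$$E(u\circ f_r)\leq kE(u)-c\,r^n.$$
\end{lemma}

\begin{proof}
For $g'\in\mathcal{S}$ and $X\in\R^{n\times n}$, set
$$G(g',X)=\big(\tr(X^tg'X)\big)^{n/2}-(\tr g')^{n/2}\det X.$$
Whatever $g'$ is, we have
\begin{equation}\label{eq:Gzero}
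G(g',X)=0\quad\text{if $X$ is a positive multiple of a rotation}.
\end{equation}

\textsc{Step I).} We first fix the gain. The matrix $S=g-\frac{\tr g}{n}I$ is traceless and nonzero, and $\tr g>0$. Therefore
$$\frac{d}{dt}\Big|_{t=0}G(g,I-tS)=-n(\tr g)^{\frac n2-1}|S|^2<0.$$
Since $G(g,I)=0$, we can choose $T=I-tS$ with $G(g,T)<0$. By continuity there are $a,\sigma>0$ such that
\begin{equation}\label{eq:gain}
G(g',T)\leq-a\quad\text{for all $g'\in\mathcal{S}$ with $|g'-g|\leq\sigma$}.
\end{equation}

\textsc{Step II).} We now make the error smaller than the gain. Let $R=C_T$, and let $M_0>0$ be an upper bound for $G(g',X)$ when $|g'-g|\leq\sigma$ and $\|X\|\leq C_T$. Take $f$ and $Z$ from Proposition \ref{prop:f} with
$$\delta=\frac{a|B_1|}{2M_0},$$
and set $k=\deg f$ and $c=a|B_1|/2$. All these choices depend only on $g$.

\medskip

\textsc{Step III).} Let $u$ satisfy \eqref{eq:close}, and define
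$$f_r(x)=x_0+rf\Big(\frac{x-x_0}{r}\Big).$$
Thus $u\circ f_r$ equals $u$ outside $B_{2r}(x_0)$, and inside this ball it carries $k-1$ concentrated copies of $u$. The form $\Theta=|du|^n\,d\mathrm{vol}$ is continuous on $\Sn$, and in coordinates it equals $(\tr g_u)^{n/2}dx$. The degree formula for Lipschitz maps gives
$$kE(u)=\int_{\Sn}f_r^*\Theta=\int_{\R^n}\big(\tr g_u(f_r)\big)^{n/2}\det Df_r\,dx.$$
By the chain rule, a change of variables and \eqref{eq:Gzero}, we obtain
\begin{align*}
E(u\circ f_r)-kE(u)&=\int_{\R^n}G\big(g_u(f_r),Df_r\big)\,dx\\
&=r^n\int_{B_1\cup Z}G\big(g_u(x_0+rf),Df\big)\,dx.
\end{align*}
On $B_1\cup Z$ we have $|f|\leq R$, so \eqref{eq:close} applies. By \eqref{eq:gain} and the choice of $\delta$, the last integral is at most $-a|B_1|+M_0\delta=-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strict}]
The set where $u$ is not conformal is open and nonempty, so it contains a point $x_0\in\R^n$. Apply Lemma \ref{lem:key} with $g=g_u(x_0)$. Condition \eqref{eq:close} holds for small $r$, because $g_u$ is continuous.
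\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alt}]
Suppose that only finitely many classes are attained. By Proposition \ref{prop:ratio}, one of them, say $\alpha$, maximizes $\nu/e$ over $\pi_n(N)\setminus\{0\}$. By (H) we have $\nu(\alpha)>0$. Since $\nu(k\alpha)=k\nu(\alpha)$, maximality gives
$$e(k\alpha)\geq k\,e(\alpha)\quad\text{for every }k\geq1.$$
Let $u$ be a minimizer for $\alpha$. If $f$ has degree $k$, then $u\circ f$ lies in the class of $k\alpha$. Hence Theorem \ref{thm:strict} and Lemma \ref{lem:class}\,-\,b) force $u$ to be weakly conformal.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
The proof is based on the following property of the target:
\begin{itemize}
\item[(C)] every weakly conformal $C^1$ solution $v:\R^n\to N$ of \eqref{eq:EL} is constant.
\end{itemize}
We first show that (C) makes Theorem \ref{thm:strict} uniform over all minimizers. We then verify (C) in cases b) and c).

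\begin{proposition}\label{prop:uniform}
Assume \emph{(C)}. There are $K>1$ and $c_0>0$ such that, for every attained $\alpha\neq0$,
$$e(k\alpha)\leq k\,e(\alpha)-c_0\quad\text{for some integer }1\leq k\leq K.$$
\end{proposition}

\begin{proof}
If not, there are classes $\alpha_j\neq0$, with minimizers $u_j$, such that
\begin{equation}\label{eq:contra}
e(k\alpha_j)>kE(u_j)-1/j\quad\text{for }1\leq k\leq j.
\end{equation}
Since $u_j$ is $C^1$ on $\Sn$, its Euclidean gradient is $O(|x|^{-2})$ at infinity. Thus $|du_j|$ has a positive maximum on $\R^n$. Composing with a translation and a dilation, which affect neither the class nor the energy, we may assume that
$$|du_j|\leq|du_j(0)|=1\quad\text{on }\R^n.$$
The right-hand side of \eqref{eq:EL} is then uniformly bounded. By (R2), a subsequence converges in $C^1_{\mathrm{loc}}(\R^n)$ to a solution $v$ with $|dv(0)|=1$.

By (C), there is $x_0$ such that $g=g_v(x_0)$ is not a multiple of the identity. Let $k,R,\sigma,c$ be given by Lemma \ref{lem:key}, and fix $r>0$ such that $|g_v-g|\leq\sigma/2$ on $\overline{B}_{Rr}(x_0)$. For large $j$ the map $u_j$ satisfies \eqref{eq:close}, and therefore
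$$e(k\alpha_j)\leq kE(u_j)-c\,r^n.$$
Since $k$, $c$ and $r$ do not depend on $j$, this contradicts \eqref{eq:contra}.
\end{proof}

The next lemma is related to the results of Frances \cite{Fra} on singularities of conformal immersions. Our maps may have critical points, so we give a direct proof. It uses the standard prolongation of the equation for the conformal factor, see \cite{BEG}.

\begin{lemma}\label{lem:equidim}
If $\dim N=n\geq3$ and $h$ is not locally conformally flat, then \emph{(C)} holds.
\end{lemma}

\begin{proof}
Suppose that $v:\R^n\to N$ is a nonconstant weakly conformal $C^1$ solution. Write $\tilde h=v^*h=\lambda^2|dx|^2$, with $\lambda\geq0$ continuous, and let $U=\{\lambda>0\}$. By (R3), $v$ is a smooth local isometry from $(U,\tilde h)$ to $N$. We shall prove that $v(U)$ is dense in $N$.

\medskip

\textsc{Step I).} Let $P$ be the Schouten tensor, regarded as an endomorphism. The metric $\lambda^{-2}\tilde h$ is flat, so the conformal transformation law of $P$ gives
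$$P+\frac{\nabla^2\lambda}{\lambda}-\frac{|\nabla\lambda|^2}{2\lambda^2}\,\mathrm{Id}=0\quad\text{on }U,$$
where all quantities refer to $\tilde h$. Set $\xi=\nabla\lambda$ and $q=|\xi|^2/(2\lambda)$. For every tangent vector $X$ we obtain
\begin{equation}\label{eq:ODE}
X\lambda=\langle\xi,X\rangle,\qquad\nabla_X\xi=qX-\lambda PX,\qquad Xq=-\langle PX,\xi\rangle.
\end{equation}
This system is \emph{linear} in $(\lambda,\xi,q)$, and it makes sense along any curve of $(N,h)$. Along a curve it preserves the quantity $|\xi|^2-2\lambda q$.

Fix $x_0\in U$ and let $p=v(x_0)$. Let $V\subset N$ be the complement of the cut locus of $p$, which is open and dense. For $y\in V$, let $\gamma_y:[0,1]\to V$ be the minimizing geodesic from $p$ to $y$. We solve \eqref{eq:ODE} along $\gamma_y$ with initial datum $(\lambda,dv(\xi),q)(x_0)$, and we call $(\bar\lambda,\bar\xi,\bar q)(y)$ the final value. This triple is smooth on $V$. It never vanishes, since the initial datum is nonzero, and it satisfies
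\begin{equation}\label{eq:null}
|\bar\xi|^2=2\bar\lambda\bar q.
\end{equation}

\textsc{Step II).} Let $V_+$ be the open set of those $y\in V$ such that $\bar\lambda>0$ on the whole of $\gamma_y$. For $y\in V_+$, consider the $\tilde h$-geodesic from $x_0$ which lifts $\gamma_y$. As long as it exists, $\lambda=\bar\lambda\circ v$ along it, by uniqueness for \eqref{eq:ODE}. So $\lambda$ is bounded away from zero along the lift, and its Euclidean speed $|\dot\gamma_y|/\lambda$ is bounded. The lift thus stays in a compact subset of $U$, and it exists on $[0,1]$.

Its endpoint defines a smooth map $s:V_+\to U$ with $v\circ s=\mathrm{id}$. In particular $V_+\subset v(U)$. Moreover, $s$ is a local isometry which carries $(\bar\lambda,\bar\xi,\bar q)$ to $(\lambda,\xi,q)$. Hence
\begin{equation}\label{eq:hess}
\nabla\bar\xi=\bar q\,\mathrm{Id}-\bar\lambda P
\end{equation}
on $V_+$ and, by continuity, on the closure of $V_+$ in $V$.

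\medskip

\textsc{Step III).} Let $F$ be the set of those $y\in V$ which are the first zero of $\bar\lambda$ on $\gamma_y$. Such points lie in the closure of $V_+$. At $y\in F$, identity \eqref{eq:null} gives $\bar\xi=0$, and so $\bar q\neq0$. By \eqref{eq:hess}, $y$ is a nondegenerate, hence isolated, zero of the vector field $\bar\xi$. Thus $F$ is countable, and $V\setminus V_+$ is contained in countably many geodesics issuing from $p$.

It follows that $V_+$, and with it $v(U)$, is dense in $N$. The Weyl tensor of $h$ (the Cotton tensor if $n=3$) vanishes on $v(U)$, and therefore on $N$. By the Weyl--Schouten theorem $h$ is locally conformally flat, a contradiction.
\end{proof}

In higher codimension we count jets, in the manner of Thom's transversality theorem.

\begin{lemma}\label{lem:generic}
Let $m=\dim N>n\geq3$. There is a set $\mathcal{G}$ of smooth metrics on $N$, open and dense in the $C^\infty$ topology, for which \emph{(C)} holds.
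\end{lemma}

\begin{proof}
Let $v$ be a nonconstant weakly conformal solution. Near a point where $dv\neq0$ it is a smooth conformal immersion. By conformal invariance it is $n$-harmonic for the metric $v^*h$, for which $|dv|^2\equiv n$. So it is a harmonic isometric immersion, that is, it is minimal. It is therefore enough to exclude germs of conformal minimal immersions of $\R^n$ into $N$.

For $r\geq1$, let $\mathcal{J}$ be the space of polynomials of degree at most $r$ on $\R^m$ with values in the symmetric $m\times m$ matrices. Let $\mathcal{B}\subset\mathcal{J}$ be the set of $r$-jets at $0$ of the metrics $h$ which admit a germ of conformal minimal immersion $v:(\R^n,0)\to(\R^m,0)$. We write $p_r=\binom{n+r}{n}$ for the dimension of the space of $r$-jets of functions of $n$ variables.

\medskip

\textsc{Step I).} We claim that, for large $r$, the set $\mathcal{B}$ lies in a closed semialgebraic set $\Sigma\subset\mathcal{J}$ of codimension greater than $m$.

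Given $h$ and $v$ as above, choose vectors $W_1,\dots,W_{m-n}$ which complete $\de_1v(0),\dots,\de_nv(0)$ to a basis. Choose functions $c_a^i(x)$ such that the fields $W_a+\sum_ic_a^i\,\de_iv$ are $h$-normal to the immersion. Then
$$\Phi(x,y)=v(x)+\sum_{a=1}^{m-n}y_a\Big(W_a+\sum_{i=1}^nc_a^i(x)\,\de_iv(x)\Big)$$
is a local diffeomorphism at $0$. We use the indices $i,j$ for the $x$-variables and $a$ for the $y$-variables. On $\{y=0\}$, the metric $\hat h=\Phi^*h$ satisfies
\begin{equation}\label{eq:linear}
(\hat h_{ij})\text{ is a multiple of }I,\qquad\hat h_{ia}=0,\qquad\sum_{i=1}^n\de_{y_a}\hat h_{ii}=0.
\end{equation}
The last identity expresses minimality, since the second fundamental form has components $-\frac12\de_{y_a}\hat h_{ij}$.

The three groups of conditions in \eqref{eq:linear} are linear and involve disjoint sets of Taylor coefficients. They confine the $r$-jet of $\hat h$ to a fixed subspace of $\mathcal{J}$ of codimension
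$$\Big(\frac{n(n+1)}{2}-1\Big)p_r+n(m-n)p_r+(m-n)p_{r-1}.$$
On the other hand, the $(r+1)$-jet of $\Phi$ is a polynomial function of the $(r+1)$-jet of $v$, the vectors $W_a$ and the $r$-jets of the $c_a^i$. These amount to at most
$$m\,p_{r+1}+m(m-n)+n(m-n)p_r$$
parameters. Finally, the $r$-jet of $h=(\Phi^{-1})^*\hat h$ is a rational function of the $r$-jet of $\hat h$ and the $(r+1)$-jet of $\Phi$, regular where $\det D\Phi(0)\neq0$.

Images under such maps and closures preserve semialgebraic sets and do not increase their dimension \cite[Chapter 2]{BCR}. Hence $\mathcal{B}$ lies in a closed semialgebraic set of codimension at least
\begin{align*}
&\Big(\frac{n(n+1)}{2}-1\Big)p_r+(m-n)p_{r-1}-m\,p_{r+1}-m(m-n)\\
&\qquad=\Big(\frac{(n+1)(n-2)}{2}+o(1)\Big)p_r\qquad\text{as }r\to\infty,
\end{align*}
where we have used $p_{r\pm1}/p_r\to1$. Since $n\geq3$, this tends to infinity, and the claim follows.

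\medskip

\textsc{Step II).} Fix such $r$ and $\Sigma$. Let $A$ be a compact subset of a coordinate chart of $N$, and let $j_xh\in\mathcal{J}$ be the Taylor polynomial of $h(x+\cdot)$ in that chart. The set
$$\mathcal{G}_A=\{h:\ j_xh\notin\Sigma\text{ for every }x\in A\}$$
is open, because $\Sigma$ is closed.

To prove that it is dense, take a cut-off function $\chi$ supported in the chart and equal to $1$ near $A$. Consider the metrics $h+\chi Y$, with $Y\in\mathcal{J}$ small. If $h+\chi Y\notin\mathcal{G}_A$, then
$$Y=(S-j_xh)(\,\cdot-x)\quad\text{for some }S\in\Sigma\text{ and }x\in A.$$
The right-hand side is smooth in $(S,x)$, and $\Sigma$ is a finite union of manifolds of dimension less than $\dim\mathcal{J}-m$. So these $Y$ form a null set, and $\mathcal{G}_A$ is dense. It remains to cover $N$ by finitely many sets $A$ and to let $\mathcal{G}$ be the intersection of the corresponding $\mathcal{G}_A$.
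\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Property (C) holds in all three cases. In case a) the differential of $v$ has a kernel at every point, so weak conformality forces $dv\equiv0$. Cases b) and c) are Lemmas \ref{lem:equidim} and \ref{lem:generic}. Let $K$ and $c_0$ be as in Proposition \ref{prop:uniform}. Choose $\alpha_0$ with $\nu(\alpha_0)>0$ and set $L_0=e(\alpha_0)$. For $L\geq L_0$ we have $0<\Lambda(L)<\infty$.

Let $\alpha$ be attained, with $e(\alpha)\leq L$ and $\nu(\alpha)>0$, and take $k\leq K$ from Proposition \ref{prop:uniform}. Then $k\alpha\neq0$ and $e(k\alpha)\leq KL$, so that
$$\Lambda(KL)\geq\frac{\nu(k\alpha)}{e(k\alpha)}\geq\frac{k\,\nu(\alpha)}{k\,e(\alpha)-c_0}\geq\Big(1+\frac{c_0}{KL}\Big)\frac{\nu(\alpha)}{e(\alpha)}.$$
Taking the supremum over $\alpha$ and using Proposition \ref{prop:ratio}, we find
$$\Lambda(KL)\geq\Big(1+\frac{c_0}{KL}\Big)\Lambda(L)>\Lambda(L).$$
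By Proposition \ref{prop:ratio} again, there is an attained class $\beta$ with $e(\beta)\leq KL$ and $\nu(\beta)/e(\beta)>\Lambda(L)$. The last inequality implies $e(\beta)>L$, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}
We identify $\pi_n(N)$ with $\Z$ through the degree, so that (H) holds with $\nu(d)=|d|$. Composing with a reflection of the domain shows that $e(-d)=e(d)$, and that $d$ is attained if and only if $-d$ is.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Set $c_1=n^{n/2}\,\mathrm{Vol}(N,h)$. We first note that
\begin{equation}\label{eq:lineargrowth}
c_1d\leq e(d)\leq e(1)\,d\quad\text{for every }d\geq1.
\end{equation}
The lower bound follows by integrating $|du|^n\geq n^{n/2}Ju$, where $Ju$ is the Jacobian. For the upper bound, take a $C^1$ map of degree one. Compose it with a self-map of $\Sn$ which collapses the geodesic ball $B_s(\infty)$ to its centre, is the identity outside $B_{2s}(\infty)$, and has Lipschitz constant bounded independently of $s$. The energy changes by $O(s^n)$, and the new map is constant outside a Euclidean ball. Placing $d$ disjoint translates of it side by side and letting $s\to0$, we obtain \eqref{eq:lineargrowth}.

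\medskip

\noindent-\,\,\emph{Proof of assertion} a). A conformal diffeomorphism from $\Sn$ onto $N$ has energy $c_1$. So $e(1)=c_1$, the degrees $0$ and $\pm1$ are attained, and $e(d)=c_1d$ by \eqref{eq:lineargrowth}. A minimizer of degree $d\geq1$ must then satisfy $|du|^n=n^{n/2}Ju$ everywhere, that is, it is weakly conformal with nonnegative Jacobian. By Liouville's theorem in the form of Gehring and Reshetnyak (see \cite{IM}), for $n\geq3$ a nonconstant $W^{1,n}$ self-map of the round sphere with these properties is a M\"obius transformation. Hence $d=1$.

\medskip

\noindent-\,\,\emph{Proof of assertion} b). By Kuiper's theorem \cite{Kui}, a closed, simply connected, locally conformally flat manifold is conformally diffeomorphic to the round sphere. Thus $h$ is not locally conformally flat, and Theorem \ref{thm:main}\,-\,b) applies. Its proof allows us to take $L_0=e(1)$.

Given $d\geq1$, we choose $L=e(1)\,d$ and obtain an attained degree $d'\geq1$ with
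$$e(1)\,d<e(d')\leq Ke(1)\,d.$$
By \eqref{eq:lineargrowth}, this gives $d<d'\leq K'd$ with $K'=Ke(1)/c_1$.
\end{proof}

\end{document}
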